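\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\def\C{\mathbb C}\def\R{\mathbb R}\def\Z{\mathbb Z}\def\bT{\mathbb T}
\def\t{\mathfrak t}\def\e{\epsilon}
\def\cB{\mathcal B}\def\cD{\mathcal D}\def\cF{\mathcal F}\def\cL{\mathcal L}
\def\cM{\mathcal M}\def\cN{\mathcal N}\def\cO{\mathcal O}\def\cR{\mathcal R}
\def\cS{\mathcal S}\def\cZ{\mathcal Z}
\def\re{\operatorname{Re}}\def\im{\operatorname{Im}}
\def\RHom{\operatorname{RHom}}\def\wt{\operatorname{wt}}
\def\Tw{\operatorname{Tw}}\def\Ch{\operatorname{Ch}}

\title[Categorical monodromy for $G/P$]{The categorical monodromy of the quantum cohomology of $G/P$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
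Let $Y$ be a smooth anticanonical hypersurface in a flag manifold $G/P$. We show that the fundamental group of the complement of the conifold locus $\det(1-c_1\star_q)=0$ acts on the derived category of $Y$ by line bundles and spherical twists, and that this action induces the monodromy of the quantum periods of $Y$. This is Kontsevich's monodromy conjecture for these Calabi--Yau manifolds, in all Lie types and Picard ranks. The main step is to prove that the braid monodromy of the quantum spectrum of $G/P$ fixes the objects of a full exceptional collection, and not only their classes. We obtain this from a Hartogs extension theorem in two equivariant parameters.
\end{abstract}

\maketitle

\section{Introduction}

Let $G$ be a complex simple Lie group of adjoint type and of rank at least two, let $P\subset G$ be a proper parabolic subgroup, and let $X=G/P$. We put $n=\dim X$, $N=\dim H^*(X)$ and $c_1=c_1(X)$. Cohomology has complex coefficients, and $D^b$ denotes the bounded derived category of coherent sheaves. Each $h\in H^2(X)$ determines a small quantum product $\star_h$, which depends only on the point $q=e^h$ of the torus $H^2(X,\C^*)$. Consider the open set
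$$\cM=\{q\in H^2(X,\C^*) \mid \det(1-c_1\star_h)\ne0\}.$$
Its complement is the {\it conifold locus}. For $X=G/B$ this locus can be written down from the root system. Indeed, by Kim's theorem \cite{Ki1} the quantum cohomology ring is presented by the integrals of the Toda lattice, and Mare's construction \cite{Ma} expresses $c_1\star_h$ through divided difference operators.

Let $Y\subset X$ be a smooth anticanonical hypersurface, and let $e^{h/z}\sum_d e^{h\cdot d}J_d(z)$ be the $J$-function of $X$. The {\it period} of a class $V\in K(X)$ is
\begin{equation}\label{period}
\Pi_V(h)=\int_Y\widehat\Gamma_Y\Ch(V)\,e^{-h}\sum_d e^{h\cdot d}J_d(-1)\prod_{k=1}^{c_1\cdot d}(c_1-k).
\end{equation}
Here $\widehat\Gamma$ is the Gamma class and $\Ch=\sum_k(2\pi i)^k{\rm ch}_k$. The series converges for small $q$ and depends only on $V|_Y$. By the hyperplane section theorem \cite{Ki2}, these functions are the quantum periods of $Y$ (see \cite{Ir1}), up to the mirror map and a common factor. Mirror symmetry interprets them as periods of a family over $\cM$. This led Kontsevich to conjecture that their monodromy is induced by autoequivalences of $D^b(Y)$ (see \cite{Kon}, \cite{Ho}, \cite{ST}).

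Fix a base point $q_0=e^{h_0}$ close to the large radius limit. For a line bundle $L$ on $X$, let $\gamma_L$ be the loop $h_0+2\pi is\,c_1(L)$, $0\le s\le1$.

\begin{theorem}\label{main}
There is a homomorphism $\rho:\pi_1(\cM,q_0)\to{\rm Aut}\,D^b(Y)$ with the following properties.
\begin{itemize}
\item[(i)] $\rho(\gamma_L)$ is the tensor product with $L|_Y$.
\item[(ii)] A positive meridian at a general point of the conifold locus, where $1$ is an eigenvalue of multiplicity $k$, is sent to a composition of $k$ spherical twists. For $X=G/B$ one has $k=1$.
\item[(iii)] The periods continue along all paths in $\cM$. Continuation along a loop $\gamma$ takes $\Pi_V$ to $\Pi_{V'}$, where $V'|_Y=\rho(\gamma)^{-1}(V|_Y)$.
\end{itemize}
A homomorphism satisfying {\rm(i)} and {\rm(ii)} also exists with the total space of $K_X$ in place of $Y$.
\end{theorem}

We will deduce this from a statement about $X$ itself. Let $\Delta\subset\C$ be a finite set. A {\it vanishing path} is an isotopy class of simple arcs which join a point of $\Delta$ to $-\infty$ and avoid the other points. A {\it distinguished system} consists of disjoint vanishing paths, one for each point, numbered from bottom to top near $-\infty$. A {\it marking} of $\Delta$ in a triangulated category assigns to each vanishing path an exceptional object, up to shift, subject to two rules:
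\begin{itemize}
\item every distinguished system gives an exceptional collection $(E_1,\dots,E_r)$;
\item moving the $(j+1)$-st path across the $j$-th point replaces $E_{j+1}$ by its left mutation through $E_j$.
\end{itemize}
Since mutations satisfy the braid relations \cite{Bo}, one collection attached to one distinguished system determines a marking. Markings can be transported along any motion of $\Delta$. A {\it locally constant} family of markings over a connected base is therefore the same as an exceptional collection fixed by the braid monodromy.

The big quantum product $\star_\tau$ of $X$ converges near the large radius limit and is generically semisimple, by a theorem of Li, Liu, Yu and Zhang \cite{LLYZ}. Given $R>0$, a large number $\ell$ and a small ball $\mathcal U$ about $0$ in $\bigoplus_{k\ne1}H^{2k}(X)$, put
$$\cB=\{\tau=h-\ell c_1+\tau'\mid h\in H^2(X),\ |\re h|<R,\ \tau'\in\mathcal U\}.$$
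Let $u_1,\dots,u_N$ be the eigenvalues of quantum multiplication by the Euler vector field, and let $\cB^\circ$ be the dense open set on which they are distinct. Let $\mathsf L(\tau,z)$ be the standard fundamental solution of the quantum connection, and let $\mathsf{Gr}$ act on $H^{2k}(X)$ by $k-n/2$. Each $V\in K(X)$ gives a flat section
$$\cZ_V=(2\pi)^{-n/2}\,\mathsf L(\tau,z)z^{-\mathsf{Gr}}z^{c_1}\widehat\Gamma_X\Ch(V).$$
If the numbers $\im u_j$ are distinct, there is a unique basis of flat sections asymptotic to $e^{-u_j/z}\Psi_j$ as $z\to0$ with $|\arg z|\le\pi/2$, where the $\Psi_j$ are the normalized idempotents \cite[Section 2]{GGI}. We call it the {\it asymptotic basis}; like the $\Psi_j$, it is defined up to signs.

\begin{theorem}\label{key}
Let $R>0$. If $\ell$ is large and $\mathcal U$ is small, the sets $\{-u_1,\dots,-u_N\}$, $\tau\in\cB^\circ$, carry a locally constant family of markings by full exceptional collections of $D^b(X)$, such that:
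\begin{itemize}
\item[(a)] translating $\tau$ by $2\pi i\,c_1(L)$ tensors the marking with $L$;
\item[(b)] if the $\im u_j$ are distinct and $E_j$ is the object of the horizontal path from $-u_j$, then $\cZ_{E_1},\dots,\cZ_{E_N}$ is the asymptotic basis.
\end{itemize}
\end{theorem}

Theorem \ref{main} is derived from Theorem \ref{key} in section 2. For the proof of Theorem \ref{key} we introduce the equivariant parameter $\lambda$ of a two-dimensional torus (section 3). When $\lambda$ is large, only fixed points and invariant curves matter, and the markings can be constructed explicitly (section 4). Spherical twists turn these markings into a local system on the complement of a hypersurface in a domain of $\C^3$, and such a local system extends across strictly pseudoconcave boundaries (section 5). In this way we reach $\lambda=0$, where we read off the exceptional collection (section 6). Part (b) then follows from the maximum principle (section 7).

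{\bf Remarks.} 1. In Picard rank one $\pi_1(\cM)$ is free. In higher rank the essential problem is to verify its relations on the level of functors. Actions of this kind are known for quasi-symmetric GIT quotients \cite{HLS} and for $T^*(G/B)$ \cite{BR}, where the discriminant is an arrangement of subtori. In toric situations they have been studied through explicit kernels \cite{Ho} and through mirror symmetry \cite{Han}, \cite{SVdB}. We know of no earlier result for anticanonical hypersurfaces in a general $G/B$. We do not prove that $\rho$ is faithful, nor do we prove homological mirror symmetry.

2. Full exceptional collections on $G/P$ were constructed by Samokhin and van der Kallen \cite{SvdK}; we do not use their result. Part (b) of Theorem \ref{key} is the statement of Gamma conjecture II \cite{GGI}, which refines Dubrovin's conjecture \cite{Du}; see \cite{HKLS} for earlier cases. We prove it because (iii) requires it. It concerns classes in $K(X)$, and it does not yield the homomorphism $\rho$. The reason is that an exceptional pair can have Euler form zero without being orthogonal, as does $(\cO,\cO(C))$ for a $(-2)$-curve $C$ on a rational surface. A braid can thus fix the classes of a collection and move its objects.

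3. Several ideas below are borrowed. The objects of section 4 are built by the window method of \cite{Te1}, \cite{HL}, \cite{BFK}, and are analogues of stable envelopes \cite{MO}. Equivariant asymptotic bases were studied in \cite{CV}. The transform in $\lambda$ used in section 4 follows the point of view of \cite{Te2}. Lemma \ref{hartogs} is a Lefschetz type theorem, as in \cite{GM}. The descent in Lemma \ref{nolink} imitates attractor flows \cite{KoSo}. For the general picture of exceptional objects attached to paths in families, see \cite{GMW} and \cite{KS}.

\section{The action of $\pi_1(\cM)$}

We use the Zariski--van Kampen theorem in the following form. Let $U$ be a simply connected complex manifold, and let $\mathbb H$ be a disc, a left half-plane or $\C$. Let $\Sigma\subset U\times\mathbb H$ be a hypersurface which is proper over $U$, and let $U^\circ$ be the locus over which it is unramified. Then $\pi_1((U\times\mathbb H)\setminus\Sigma)$ is the quotient of the free fundamental group of a general fibre by the braid monodromy of $\pi_1(U^\circ)$. Base points are taken near the boundary of $\mathbb H$, or near $-\infty$.

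We write $\Tw_A$ for the twist along a spherical object $A$ \cite{ST}.

\begin{lemma}\label{twists}
Let $\iota$ be the restriction to $Y$, or the direct image under the zero section of $K_X$. A locally constant family of markings over $U^\circ$ in $D^b(X)$ defines a homomorphism on $\pi_1((U\times\mathbb H)\setminus\Sigma)$, which sends the positive meridian along a vanishing path with object $E$ to $\Tw_{\iota E}$. For $K_X$ this also holds equivariantly for a torus of $G$, and the action of $\Tw_{\iota E}$ on isomorphism classes determines $E$ up to shift.
\end{lemma}

\begin{proof}
By Serre duality, $\RHom(\iota E,\iota E')$ is an extension of $\RHom(E,E')$ and a shift of $\RHom(E',E)^*$. Hence $\iota E$ is spherical if $E$ is exceptional, and $\iota$ takes the left mutation of $E'$ through $E$ to $\Tw_{\iota E}(\iota E')$. The identity $\Tw_A\Tw_{A'}\Tw_A^{-1}\cong\Tw_{\Tw_AA'}$ of \cite[Lemma 2.11]{ST} shows that the homomorphism on the free group of a fibre is independent of the distinguished system. It is then invariant under braid monodromy, and so it descends.

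If $\Tw_A$ and $\Tw_{A'}$ act in the same way for spherical objects on $K_X$, then $\Tw_{A'}A\cong A[-n]$. The map $A\to\Tw_{A'}A$ is therefore zero. So $A$ is a summand of $\RHom(A',A)\otimes A'$, and hence a shift of $A'$. Pushing forward to $X$ recovers $E$ from $\iota E$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Choose $R$ so large that $\cM_R=\cM\cap\{|\re h|<R\}$ contains $q_0$ and is homotopy equivalent to $\cM$. Let $\Sigma\subset\cB\times\C$ consist of the pairs $(\tau,u_j)$. We apply Theorem \ref{key} and Lemma \ref{twists} in the coordinate $-u$. The fundamental group of $((\cB\times\C)\setminus\Sigma)/H^2(X,2\pi i\Z)$ is a semidirect product, split by the section $u=+\infty$. By (a), the homomorphism of the lemma extends to it if we let the lattice act by line bundles.

The eigenvalues at $h-\ell c_1$ are $e^{-\ell}$ times those at $h$. So $\cM_R$ is the slice $\tau'=0$, $u=e^{-\ell}$ of this quotient, and we define $\rho$ by restriction. Property (i) holds by construction.

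By homogeneity, a meridian as in (ii) is homotopic to a small circle in the $u$-line around an eigenvalue of multiplicity $k$. After a small perturbation of $\tau$, this circle encloses $k$ simple eigenvalues. This gives (ii). For $G/B$ the small quantum ring is generically semisimple \cite{Kos} and is generated by $H^2$. The derivatives of $u_j$ along $H^2$ are the corresponding eigenvalues of divisor classes, so the $u_j$ are generically distinct and $k=1$.

For (iii), consider the transform
$$\check\Pi_V(\tau,u)=\frac1{2\pi i}\int e^{us}(2\pi/s)^{n/2}\big(1,\cZ_V(\tau,1/s)\big)\,ds\qquad(u\gg0),$$
taken along a Hankel contour from $\arg s=-\pi$ to $\arg s=\pi$. For $\tau=h\in H^2(X)$, the homogeneity of $J_d$ gives
$$(2\pi z)^{n/2}(1,\cZ_V)=\sum_d\int_Xe^{h\cdot d-h}J_d(-1)\,z^{c_1-c_1\cdot d}\,\widehat\Gamma_X\Ch(V).$$
The transform of $z^{c_1-k}$ is
$$\frac{u^{c_1-k-1}}{\Gamma(c_1-k)}=u^{c_1-k-1}\,\frac{c_1(c_1-1)\cdots(c_1-k)}{\Gamma(1+c_1)}.$$
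Hence $\check\Pi_V(h,u)=u^{-1}\Pi_V(h-c_1\log u)$. The transform of the vector $z^{n/2}\cZ_V$ satisfies a linear differential system in $(\tau,u)$ with poles only on $\Sigma$. So $\check\Pi_V$ continues along all paths off $\Sigma$, and it suffices to compute its monodromy on generators. For $\gamma_L$ this is immediate from (\ref{period}).

Now fix $\tau$ with distinct $\im u_j$, and let $E_j$ be as in (b). Let $y_j$ be the flat section asymptotic to $e^{-u_j/z}\Psi_j$ in the half-plane about the negative real axis, with the same choice of $\Psi_j$ as for $\cZ_{E_j}$. The Poincar\'e pairing satisfies $(\cZ_V(e^{-\pi i}z),\cZ_W(z))=\chi(V,W)$, and the asymptotic bases of opposite directions are dual \cite[Section 2]{GGI}. Therefore $\cZ_V=\sum\chi(V,E_j)y_j$ for $\arg z=-\pi$, and $\cZ_V=\sum\chi(E_j,V)y_j$ for $\arg z=\pi$. The factor $z^{n/2}$ differs by $(-1)^n$ on the two ends of the contour, and $\chi(V,E_j)-(-1)^n\chi(E_j,V)$ is the Euler form $\chi_Y(V,E_j)$ of the restrictions to $Y$. Up to an entire function of $u$, we obtain
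$$\check\Pi_V=\sum_j\chi_Y(V,E_j)\,g_j,\qquad g_j(u)=\frac1{2\pi i}\int_{-1}^{-\infty}e^{us}(2\pi/s)^{n/2}(1,y_j)\,ds,$$
with $\arg s=\pi$.

Let $\varphi_j(u)$ be the termwise transform of the asymptotic series of $(2\pi z)^{n/2}(1,\cZ_{E_j})$. It converges near $u_j$, and the asymptotic solutions are its Laplace transforms along the rays from $u_j$ \cite{BJL}. Thus $\check\Pi_{E_j}=\varphi_j$ on $u_j+\R_{>0}$, and
$$g_j(u)=\frac1{2\pi i}\int_{u_j}^{u_j-\infty}\varphi_j(u')\frac{e^{u'-u}}{u'-u}\,du',\qquad\arg(u'-u_j)=-\pi.$$
By the Plemelj formula, $g_j$ changes by $-\varphi_j$ along the positive meridian of $u_j$. The other $g_k$ do not change. So $\check\Pi_V$ becomes $\check\Pi_V-\chi_Y(V,E_j)\check\Pi_{E_j}$, which is the action of $\Tw^{-1}_{E_j|_Y}$.
\end{proof}

\section{The equivariant quantum spectrum}

Let $\bT\subset G$ be a maximal torus. The tangent weights $\delta$ at a fixed point $p\in X$ are pairwise non-proportional roots; let $m_p$ be their sum. The $m_p$ are distinct and lie on a sphere. Each tangent weight $\alpha$ at $p$ is tangent to an invariant curve joining $p$ to $p'=s_\alpha p$, and $m_p-m_{p'}=d\alpha$ with $d>0$.

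We lift $c_1$ to the equivariant first Chern class, and we lift $h+\tau'$ by means of the Schubert basis. Put $t=e^{-\ell}$, and let $\lambda\in{\rm Lie}\,\bT$ be the equivariant parameter. By \cite[Propositions 3.2 and 3.3]{LLYZ}, the equivariant big quantum product converges near the large radius limit for each $\lambda$ outside a hypersurface. Its Taylor coefficients are polynomials in $\lambda$ of linearly growing degree. By Baire's theorem they satisfy uniform geometric bounds on some ball, hence on every ball. So we may assume that the product is holomorphic for $|\lambda|<20$ and for small $t$ and $\tau'$.

Throughout, we first choose $\ell$ large, then $\mathcal U$ small, and finally a number $\e>0$ small. Translating $h$ by $2\pi i\,c_1(L)$ will only relabel our constructions and tensor the objects with $L$. So we may assume in all estimates that $h$ is bounded.

For $V\in K_\bT(X)$ and $z>0$, let $\cZ_V(\lambda,z)$ be obtained by applying the equivariant $\mathsf L$ to the class whose restriction to $p$ is
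$$(z/2\pi)^{n/2}\prod_\delta z^{\delta/z}\,\Gamma(1+\delta/z)\cdot V|_p .$$
In $V|_p$ each character $\mu$ is replaced by $e^{2\pi i\mu(\lambda)/z}$. At $\lambda=0$ this is the section of the introduction.

We need the shift operators of \cite[Theorem 3.14, Corollaries 3.15 and 3.16]{Ir2}. To each cocharacter $k$ corresponds a matrix $\mathbb S_k(\lambda,z)$, a Laurent series in $t$ and a power series in $\tau'$, whose coefficients are polynomial in $\lambda$ and $z$. After normalization by a power of $t$, the operators $\mathbb S_ke^{-z\partial_k}$ form a representation of the cocharacter lattice and commute with the quantum connection. They are conjugate by $\mathsf L$ to the operators which act on the component at $p$ by
\begin{equation}\label{shiftdiag}
\prod_\delta\frac{\prod_{j\le0}(\delta+jz)}{\prod_{j\le-\delta(k)}(\delta+jz)}\;e^{-z\partial_k}.
\end{equation}
The functional equation of $\Gamma$ gives
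\begin{equation}\label{shift}
\cZ_V(\lambda,z)=\mathbb S_k(\lambda,z)\,\cZ_V(\lambda-zk,z).
\end{equation}
For $\tau'=0$ the matrix $\mathbb S_k$ is a Laurent polynomial in $t$, for degree reasons. Its differential equation in $\tau'$ shows that it converges when $z\ne0$ is small. By the maximum principle it is holomorphic at $z=0$ as well.

\begin{lemma}\label{crude}
The section $\cZ_V$ is holomorphic in $\lambda$. There is a constant $K$ such that $\|\cZ_V\|\le e^{K/z}$ for $|\lambda|\le10$ and small $z>0$.
\end{lemma}

\begin{proof}
The differential equations in $\tau'$ reduce both claims to $\tau'=0$. On the fixed loci of the spaces of stable maps, the cotangent line at a marked point has weight $0$ or $\alpha/j$, with $\alpha$ a root. So the coefficients of $\mathsf L$ in $t$ have poles only on the hyperplanes $\alpha(\lambda)\in z\Z\setminus\{0\}$, and the same is true of the Gamma factors. By the Frobenius recursion, $\cZ_V$ is holomorphic off these hyperplanes, in particular near $0$. Each hyperplane contains a point $zk$, because $G$ is adjoint. Near that point $\cZ_V$ is holomorphic by (\ref{shift}). By Hartogs' theorem it extends across the whole hyperplane.

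For the estimate, $O(1/z)$ applications of (\ref{shift}) reduce us to the case $\re\lambda=O(z)$. By the maximum principle on a circle of radius comparable with $z$, we may also assume that all roots and all $m_p-m_{p'}$ take values at distance at least $z/K$ from $z\Z$. The Frobenius recursion then gives the estimate with $t$ replaced by a fixed high power of $z$.

In the Schubert basis, $c_1\star$ is triangular modulo $t$, with diagonal entries $m_p$, and $\re m_p=O(z)$. In the norm which gives $H^{2j}$ the weight $t^{j/2n}$, it is diagonal up to $O(t^{1/2n})$. For this norm the equation $zt\partial_t\cZ_V=-c_1\star\cZ_V$ gives $|t\partial_t\log\|\cZ_V\||\le K(1+t^{1/2n}/z)$. Integration in $t$ completes the proof.
\end{proof}

Let $\cS$ be the spectrum of the equivariant quantum ring. It is finite and flat of degree $N$ over the space of $(\lambda,\tau)$. At $z=0$ the matrix $\mathbb S_k$ commutes with quantum multiplication, so it is multiplication by an invertible function $\mathsf S_k$ on $\cS$, the Seidel element. A {\it label} is a point of $\cS$ together with a linear form $\sigma$ such that $e^{\sigma(k)}=\mathsf S_k$ for all $k$. A character $\mu$ acts on labels by $\sigma\mapsto\sigma+2\pi i\mu$. Let $\mathsf E$ be the Euler vector field, regarded as a function on $\cS$, and put
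$$f=\sigma(\lambda)-\mathsf E .$$
On the unramified locus we have
\begin{equation}\label{df}
df=\sigma\,d\lambda-\sum_\nu a_\nu\,d\tau_\nu ,
\end{equation}
where $a_\nu$ is the function on $\cS$ given by the class $\partial\tau/\partial\tau_\nu$, and $\log t$ is counted among the $\tau_\nu$. Indeed, the right side is closed, as one sees from the diagonal entries of order $z$ in the commutation relations between the shift operators and the connection. It is homogeneous of degree one, so it is the differential of its contraction with the Euler field.

Suppose that no root vanishes at $\lambda$ and that $t$ is small. The sheets of $\cS$ then correspond to the fixed points. Let $a_p(t)=m_p+O(t)$ be the eigenvalue of $c_1\star$ on the sheet $p$. The labels are the pairs $(p,\mu)$, and
\begin{equation}\label{fp}
f_{p,\mu}=\sum_\delta(\delta\log\delta-\delta)+2\pi i\mu-\tau|_p-\int_0^t(a_p(s)-m_p)\frac{ds}s .
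\end{equation}
To see this, take $k$ with distinct $m_p(k)$. By (\ref{shiftdiag}), the lowest order terms of the characteristic polynomial of $\mathsf S_k$ give $\mathsf S_k=e^{-\partial_k\tau|_p}(\prod\delta^{\delta(k)}+O(t))$ on the sheet $p$. This extends to all $k$ by multiplicativity, and (\ref{fp}) follows from (\ref{df}). The description is valid as long as all $|\alpha(\lambda)|$ exceed $\ell^{-4}$. The integral in (\ref{fp}) is then $O(t^{1/N})$, by the H\"older continuity of eigenvalues.

\begin{lemma}\label{curve}
Suppose that $\pm\alpha$ are the only roots vanishing at $\lambda_*$. Let $C$ be an invariant curve joining $p$ to $p'$, with tangent weight $\alpha$ at $p$. For $\lambda$ near $\lambda_*$ and $t$ small, there is a holomorphic function
$$\Phi(w,\lambda)=g+\alpha w-e^w-e^{\kappa-w}+O(|e^w|^2+|e^{\kappa-w}|^2),\qquad\kappa=-d\ell+O(1),$$
defined where $|e^w|$ and $|e^{\kappa-w}|$ are less than a constant independent of $\ell$. Here $g$ and $\kappa$ do not depend on $w$. The labels on the two sheets belonging to $C$ are the critical points in $w$ of the functions $\Phi_\mu=\Phi+2\pi i\mu$, with $f=\Phi_\mu$ and $\sigma=\partial_\lambda\Phi_\mu$.
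\end{lemma}

\begin{proof}
By localization, the quantum ring has a factor $A$ of rank two which reduces to $H_\bT^*(C)$ at $t=0$. Choose $k$ with $\alpha(k)=1$, and write $\lambda=\alpha k+\lambda'$ with $\alpha(\lambda')=0$. Put $\mathsf x=t^{m_p(k)}\mathsf S_k$ and $\mathsf y=t^{-m_{p'}(k)}\mathsf S_{-k}$, so that $\mathsf{xy}=t^d$.

By (\ref{fp}), these elements of $A$ have no pole at $t=0$. There they restrict to $(p,p')$ as $(\alpha/c,0)$ and $(0,-\alpha/c')$, with units $c,c'$. Hence $\mathsf x$ generates $A$, and $\alpha=c\mathsf x-c'\mathsf y+O(t)$. Solving for $\alpha$ identifies the spectrum of $A$ locally with the hypersurface $\mathsf{xy}=t^d$ in the coordinates $(\mathsf x,\mathsf y,t,\lambda',h,\tau')$.

If $\alpha(k')=0$, then $t^{m_p(k')}\mathsf S_{k'}$ is a unit of $A$. So $\Theta=\alpha\log\mathsf x+\ell m_p-f$ is a holomorphic function of these coordinates. By (\ref{df}), $d\Theta=\alpha\,d\log\mathsf x$ when only $\mathsf x$ and $\mathsf y$ vary. Now put $\mathsf x=e^w/c$ and $\Phi=\alpha\log\mathsf x+\ell m_p-\Theta$, where $\alpha$ is an independent variable and the units are evaluated at $\alpha=0$.
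\end{proof}

We choose the branches of $g$ and $\kappa$ so that, where (\ref{fp}) also applies, the critical points $w\approx\log\alpha$ and $\kappa-w\approx\log(-\alpha)$ of $\Phi_\mu$ are the labels $(p,\mu)$ and $(p',\mu)$.

Finally, fix a two-dimensional subtorus $T\subset\bT$ which is generic in the following sense. Among the roots and the differences $m_p-m_{p'}$ with $p\ne p'$, none vanishes on $T$, and non-proportional ones remain non-proportional. From now on $\lambda$ lies in $\t={\rm Lie}\,T$, and $\sigma$ is restricted to $\t$. Let $\Lambda$ be the character lattice of $T$, and let $\cD=D^b_T(X)$. In $\cD$, $\RHom$ means the $T$-invariant part. For $E\in\cD$ we write $E(\mu)$ for the twist by $\mu\in\Lambda$, and $\wt_p(E)$ for the set of weights of the derived fibre at $p$.

\section{Exceptional objects for large equivariant parameters}

Identify $\t$ with $\t^*$ by a Euclidean product on $\t_\R$, extended bilinearly, and write $\lambda=\beta+i\xi$. To a label $x$ we attach
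$$y=\lambda+\e\sigma,\qquad F=f+\frac\e2\sigma^2,\qquad v=F-\frac{y^2}{2\e}=-\mathsf E-\frac{\lambda^2}{2\e}.$$
Thus $F$ is the critical value in $\lambda$ of $f+(\lambda-y)^2/2\e$, and $dF=\sigma\,dy$. A character $\mu$ translates $y$ by $2\pi i\e\mu$ and fixes $v$. Put $b=\re y$. Since $\re\sigma$ and $\mathsf E$ are bounded for $|\lambda|\le10$, we have
\begin{equation}\label{size}
\beta=b+O(\e),\qquad2\e\re v=|\xi|^2-|\beta|^2+O(\e).
\end{equation}
It follows that the points $(y,v)$ of the labels with $|\lambda|<10$ form a closed analytic hypersurface $\Sigma$ in $\{|b|<3,\ 2\e\re v<6\}$, and that its fibres over $y$ are finite. The purpose of the transform is precisely this finiteness. Over a general $y$, distinct labels have distinct $v$. Otherwise two branches would have the same $\lambda$ and $\sigma$, which is excluded by (\ref{fp}) and analytic continuation. Let
$$\Omega_0=\{(y,v)\mid|b|<3,\ 2\e\re v<|b|^2-4\}.$$
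By (\ref{size}), the labels in $\Omega_0$ satisfy $1.4<|\beta|<3.1$ and $|\xi|<4$.

\begin{proposition}\label{weak}
For small $\e$, the general fibres of $\Sigma\cap\Omega_0$ carry markings in $\cD$ which are locally constant in $(y,\tau)$. They are compatible with twists by $\Lambda$ and with translations of $h$. There is a finite set of objects, independent of $\e$, with the following property: over each general $y$ there is a system of parallel rays going to the left whose objects have the form $A(\mu)$, with $A$ in this set and $\sigma=2\pi i\mu+O(1)$. If $|b|>2.6$ and $\im y$ is small, any fixed object is generated by the objects of rays with $\sigma=O(1)$.
\end{proposition}

The rest of this section is the proof. We consider parameters with $1\le|\beta|\le4$, $|\xi|\le5$, and phases $|\phi|\le1/10$. Put $\beta_\phi=\re(e^{-i\phi}\lambda)$, so that $|\beta_\phi|>0.4$. The {\it height} of $w\in\C$ is $\eta(w)=\eta_\phi(w)=\im(e^{-i\phi}w)$. We will attach an object $E^\phi_x$ to the ray $F(x)-e^{i\phi}\R_{\ge0}$. The symbols $o(1)$ and $O(1)$ in the rest of this section refer to $\ell\to\infty$.

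\subsection*{Blocks and heights}
There are two overlapping zones.
\begin{itemize}
\item {\it Zone I}: $|\alpha(\lambda)|>\ell^{-4}$ for all roots. Here we assume that $\beta_\phi$ is annihilated by no root, and we let $\beta_0$ be a cocharacter in the same open chamber.
\item {\it Zone II}: $|\alpha(\lambda)|<2\ell^{-4}$ for one pair $\pm\alpha$. Here $\beta_0$ is the primitive cocharacter with $\alpha(\beta_0)=0$ and $\beta_0\cdot\beta>0$.
\end{itemize}
A {\it block} is a component $C$ of the fixed locus of $\beta_0$; it is a point or an invariant curve. Its normal bundle splits as $\cN^+\oplus\cN^-$ according to the sign of $\beta_0$. Let $f^\psi_{p,\mu}$ denote the branch of (\ref{fp}) with $\arg\delta\in(\psi-\pi,\psi+\pi]$. Unless another branch is indicated we use $\psi=\phi-\pi/2$, and we do the same for the normal weights in Lemma \ref{curve}.

Let $p,p',\alpha$ be as in section 3, and let $\psi=\arg\alpha(\lambda)$. In zone I we have the inequality
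\begin{equation}\label{edge}
\re\frac{f^\psi_{p,\mu}-f^\psi_{p',\mu}}{\alpha(\lambda)}=d\ell+O(\log\ell)>0 .
\end{equation}
Indeed, the other tangent weights at $p$ and $p'$ agree in pairs modulo $\Z\alpha$, and each pair contributes $O(\log\ell)$.

We now define a {\it lower height} $\eta^-(A)$ and an {\it upper height} $\eta^+(A)$ for $A\in D^b_T(C)$. They are the minimum, respectively the maximum, of the values on the indecomposable summands. At first we take $\e=0$.

If $C=\{p\}$, both heights of the character $\mu$ are $\eta(f_{p,\mu})$. We write $e_x$ for this character when $x=(p,\mu)$.

Let $C$ be a curve. We call $\{|e^w|,|e^{\kappa-w}|\le\ell^{-2}\}$ the {\it band}. Just outside the band we cut off the error term of $\Phi$ smoothly. This extends $\Phi$ to the whole $w$-plane without creating critical points. There is one such plane, with the function $\Phi_\mu$, for each $\mu\in\Lambda/\Z\alpha$. The function $e^{-i\phi}\Phi_\mu$ tends to $-\infty$ in a sequence of {\it valleys} at both ends. To the right valley $\im w=\phi+2\pi j$ we attach the weight $\mu+j\alpha$ at $p$. To the left valley $\im(\kappa-w)=\phi-2\pi j$ we attach the same weight at $p'$. Each valley is flanked by a {\it low} sector, where $\eta(\Phi_\mu)\to-\infty$, and by a {\it high} sector, where $\eta(\Phi_\mu)\to+\infty$.

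Up to shift, an indecomposable object $A$ is a line bundle or a cyclic torsion sheaf at $p$ or $p'$. Its derived fibres have two weights in total, and this identifies the indecomposables with the pairs of valleys in one plane. The three pairs formed from three valleys fit into an exact triangle. A direct computation on $\mathbb P^1$ shows that $\RHom(A',A)\ne0$ exactly when an arc joining the high sectors of $A'$ must cross an arc joining the low sectors of $A$. We define
$$\eta^+(A)=\inf\sup\eta(\Phi_\mu),\qquad\eta^-(A)=\sup\inf\eta(\Phi_\mu).$$
The first is taken over the arcs joining the two low sectors of $A$, and the second over the arcs joining its two high sectors. For a label $x$ of generic height, let $e_x$ be the object given by the arc through $x$ which $\Phi_\mu$ folds onto the ray $f(x)-e^{i\phi}\R_{\ge0}$. Then $\eta^\pm(e_x)=\eta(f(x))$.

We need the level curves of $\eta(\Phi_\mu)$ to have bounded extent in the direction of $\im w$. This holds if $\alpha(\beta_\phi)\ne0$, since the height is then proper on the band. It also holds if $\alpha(\lambda)=0$: then $\Phi_\mu$ is periodic, while $\re(e^{-i\phi}\Phi_\mu)$ is monotone along level curves. In both cases it survives small perturbations. So we can fix $0<r_0<\ell^{-4}$ for which it holds whenever $|\alpha(\lambda)|\le r_0$. Call $(\lambda,\phi)$ {\it regular} if every root satisfies $\alpha(\beta_\phi)\ne0$ or $|\alpha(\lambda)|<r_0$. This is an open condition, and we only use regular pairs.

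Let $g_C$ be $g$ for a curve, and $f_{p,0}$ for a point. For an indecomposable $A$ with weights $\mu$,
\begin{equation}\label{compare}
\begin{split}
\eta^+(A)&=\max_\mu\eta(g_C+2\pi i\mu(\lambda))+O(\ell^{-2}),\\
\eta^-(A)&=\min_\mu\eta(g_C+2\pi i\mu(\lambda))+O(\ell^{-2}).
\end{split}
\end{equation}
For the upper bound on $\eta^+$, join the low sectors to the band horizontally and cross the band in a straight line. For the lower bound, note that an arc leaving a low sector crosses the contour formed by the two adjacent high half-lines and a vertical segment in the band. The case of $\eta^-$ is symmetric. In particular, tensoring with $\cN^-$ or $(\cN^+)^\vee$ lowers heights by a definite amount, and tensoring with their duals raises them.

\begin{lemma}\label{block}
If $c$ is not the height of a label, then $\cL_C=\{\eta^+<c\}$ and $\cR_C=\{\eta^->c\}$ form a semiorthogonal decomposition of $D^b_T(C)$, with $\RHom(\cR_C,\cL_C)=0$. The objects $e_x$ generate $D^b_T(C)$. In the overlap of the zones, the two definitions of heights on a curve agree, where in zone I they are given by formula {\rm(\ref{global})} below, applied to the curve.
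\end{lemma}

\begin{proof}
Only curves need an argument. Orthogonality follows from the crossing criterion. If two low sectors lie in different components of $\{\eta<c\}$, a level curve separates them, and an arc of $\cR_C$ runs along it. So $\cL_C$ is the orthogonal of $\cR_C$, and conversely. Every level curve has one end in a valley, whose two flanking sectors lie on its two sides. Hence any two valleys are connected by a chain of arcs of $\cL_C$ and $\cR_C$, and these subcategories generate. The $e_x$ generate because every arc can be pushed onto them by the descending flow.

In the overlap, suppose that $\alpha(\beta_\phi)>0$. For $\phi=\arg\alpha(\lambda)$, the function $\Phi_\mu$ is near each end a small perturbation of the exponent in the Gamma integral. So the arcs through the points $(p',\mu)$ are Hankel contours, joining adjacent left valleys. The arc through $(p,\mu)$ is an Euler contour, from the right valley of weight $\mu$ to a left valley. By (\ref{edge}), as long as $\alpha(\beta_\phi)>0$, the ray from $f_{p',\mu}$ meets no other critical value of its plane, and the ray from $f_{p,\mu}$ meets only values belonging to $p'$. So this description persists. An Euler contour ends between the two Hankel contours which share its left valley, and so its height lies between theirs. This says that $\eta^\pm(e_x)=\eta(f(x))$ in the sense of zone I as well. For either definition, the objects with $\eta^+\le c$, or with $\eta^-\ge c$, form a thick subcategory. Since the $e_x$ generate and have distinct heights, the definitions agree.
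\end{proof}

For $E\in\cD$ we put
\begin{equation}\label{global}
\eta^-(E)=\min_C\eta^-(E|_C),\qquad\eta^+(E)=\max_C\eta^+(E|_C\otimes\det\cN^-).
\end{equation}

Now let $\e>0$. Given a label $x$, translate it by $\Lambda$ so that $\sigma(x)$ is bounded; then $y=\lambda(x)+O(\e)$. Replace $f_{p,\mu}$ and $\Phi_\mu(w,\cdot)$ by the critical values in $\lambda$ of their sums with $(\lambda-y)^2/2\e$. We do this for $\mu$ and $w$ in a large bounded set, and cut off the change outside it. This is a perturbation of size $O(\e)$, and the new critical values are the numbers $F$. So Lemma \ref{block} still holds, and the heights of a fixed object do not depend on the cut-off once $\e$ is small. We write $\eta(x)=\eta(F(x))$. We always take $(y,\phi)$ generic, so that the labels over $y$ are unramified, with distinct heights and distinct real parts.

The following convention takes care of uniformity. Our assertions concern small $\e$ and data in a compact set of regular pairs. It suffices to prove each of them along a subsequence of an arbitrary sequence of data with $\e\to0$. We pass to a subsequence along which the data converge, and along which every inequality between the heights of two fixed objects or labels is eventually true or eventually false. An inequality will mean an eventual one; it refines the corresponding inequality at the limit point. The decompositions of Lemma \ref{block} pass to the limit, because the level curves have uniformly bounded extent. The objects constructed below do not depend on the term of the subsequence. As there are only countably many exceptional objects, it follows that a finite set of them serves for all small $\e$.

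\subsection*{The objects $E_x^\phi$}
A {\it cut} is a family of semiorthogonal decompositions $(\cL_C,\cR_C)$ of the categories $D^b_T(C)$ with the following property. Tensoring with $\cN^-$ or $(\cN^+)^\vee$ preserves $\cL_C$, and tensoring with them often enough sends any object into $\cL_C$. The duals have the same effect with respect to $\cR_C$. A cut defines
$$\cL=\{E\mid E|_C\otimes\det\cN^-\in\cL_C\ \ \forall C\},\qquad\cR=\{E\mid E|_C\in\cR_C\ \ \forall C\}.$$
Order the blocks by decreasing $m_p(\beta_0)$. Let $\pi:X_C\to C$ be the attracting stratum of $C$, and let $j$ be its inclusion. Initial unions of strata are open, and the normal bundle of $X_C$ restricts to $\cN^-$ on $C$.

\begin{lemma}\label{window}
A cut gives a semiorthogonal decomposition $\cD=\langle\cL,\cR\rangle$. Let a second cut differ from the first only on one block $C$, where $\cL'_C=\langle\cL_C,e\rangle$ and $\cR_C=\langle e,\cR'_C\rangle$ with $e$ exceptional. Assume that tensoring with $\cN^-$ or $(\cN^+)^\vee$ sends $e$ into $\cL_C$, and that tensoring with their duals sends it into $\cR'_C$. Then $\cL'\cap\cR$ is generated by one exceptional object. On the union of $X_C$ and the earlier strata, this object is $j_*\pi^*e$.
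\end{lemma}

\begin{proof}
Filter $\RHom(A',A)$ by local cohomology along the strata, and then by order of vanishing along the blocks. Up to shifts, the graded pieces are
\begin{equation}\label{pieces}
\RHom_C\big(A'|_C,\ A|_C\otimes\det\cN^-\otimes{\rm Sym}(\cN^-\oplus(\cN^+)^\vee)\big),
\end{equation}
and only finitely many terms are nonzero. Hence $\RHom(\cR,\cL)=0$.

We prove generation by adding one stratum $X_C$ at a time. The objects supported on $X_C$ are generated by the $j_*\pi^*a$. The restriction of $j_*\pi^*a$ to $C$ is filtered by the objects $a\otimes\bigwedge^k(\cN^-)^\vee$. So $j_*\pi^*a$ lies in $\cL$ if $a\in\cL_C$, and in $\cR$ if $a\in\cR_C$. An object on the earlier strata extends across $X_C$. Tensor the extension with a high power of the ideal of $X_C$, or with the derived dual of such a power. Its restriction to $C$ then lies in $\cR_C$, respectively in $\cL_C$. So $\cL$ and $\cR$ extend, and they generate.

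For the second claim, $\cL'\cap\cR$ is zero on the strata before $X_C$. After $X_C$ is added, $j_*\pi^*e$ is exceptional by (\ref{pieces}). The preceding argument shows that it generates the category together with $\cL$ and $\cR'$. When a later stratum is added, restriction is fully faithful on $\cL'\cap\cR$ by (\ref{pieces}). It is essentially surjective, as one sees by decomposing an arbitrary extension into its three components.
\end{proof}

Apply this to the cuts just below and just above the height of a label $x$. We obtain an exceptional object $E_x=E_x^\phi$, unique up to shift, with
$$\eta^-(E_x)=\eta^+(E_x)=\eta(x).$$
By Lemma \ref{block} it does not depend on the zone. By Lemma \ref{window},
\begin{equation}\label{vanish}
\eta^+(A)<\eta^-(A')\ \Longrightarrow\ \RHom(A',A)=0 .
\end{equation}
The $E_x$ generate $\cD$, by induction on the strata. The {\it support} of an object is the finite set of labels at which it has a nonzero component with respect to this collection.

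\subsection*{Changing the phase}
We must show that the resulting marking does not depend on $\phi$. This is where we use that $T$ has finitely many invariant curves.

\begin{lemma}\label{extremal}
Let $\beta'\in\t_\R$ be nonzero, let $J$ be the set of tangent weights at $p$ with $\delta(\beta')<0$, and let $Z=\sum_{\delta\in J}[0,-\delta]$. Let $\mathfrak l$ be an oriented line on which $\beta'$ is constant. Suppose that $\wt_p(E)$ is nonempty, lies in $\mathfrak l+Z$, and contains no pair $\mu$, $\mu-\sum_J\delta$. Let $\nu$ be the first point of $\mathfrak l$ such that $\wt_p(E)\subset(-\infty,\nu]+Z$. Then for some $\delta\in J$, the line through the forward side of $\nu+Z$ parallel to $\delta$ contains a weight of $E$ at $s_\delta p$.
\end{lemma}

\begin{proof}
Some weight lies on a forward side of $\nu+Z$, say the one parallel to $\delta$. The line through this side meets $(-\infty,\nu]+Z$ only in the side itself. Decompose the restriction of $E$ to the invariant curve tangent to $\delta$. If the weight belongs to a line bundle, we are done. Otherwise it belongs to a torsion sheaf, whose two weights differ by a nonzero multiple of $\delta$. These are then the two endpoints of the side, and we repeat the argument with the adjacent sides. If it never stops, the bottom and top vertices of $\nu+Z$ are both weights. This was excluded.
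\end{proof}

\begin{lemma}\label{rotate}
In zone I, at the limit point $\e=0$, we have
\begin{equation}\label{growth}
\re(e^{-i\psi}f^\psi_{p,\mu})\le\re(e^{-i\psi}f(x))\qquad\text{for }\mu\in\wt_p(E_x^\phi),\ |\psi-\phi|<\pi/2 .
\end{equation}
In either zone there is a regular phase $\phi\in[-1/10,-1/20]$ such that $\eta^-_{\phi'}(E_x^\phi)=\eta_{\phi'}(x)$ for all labels $x$ and all regular $\phi'\ge-1/40$.
\end{lemma}

\begin{proof}
{\it Zone I.} Put $E=E_x^\phi$. Extend $\mu\mapsto e^{-i\phi}(f_{p,\mu}-f(x))$ to an affine map $A_p:\Lambda_\R\to\C$. Let $\mathfrak l_p=A_p^{-1}(\R)$, oriented so that $A_p$ is nondecreasing on it. Let $Z_p$ be the zonotope of Lemma \ref{extremal} for $\beta'=\beta_\phi$. The conditions defining $E$ give $\wt_p(E)\subset\mathfrak l_p+Z_p$. They also exclude a pair $\mu$, $\mu-\sum_J\delta$, unless $p$ is the fixed point $p_0$ of $x$.

For $\wt_p(E)\ne\emptyset$, let $\nu_p$ be as in that lemma, and put $s_p=A_p(\nu_p)$. At $p_0$ the weights are those of a Koszul complex, so $s_{p_0}=0$.

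Passing to the branch $\psi$ replaces $f_{p,\mu}$ by $f_{p,\mu-\zeta}$, where $\zeta$ is a vertex of $Z_p$ maximizing $\re(e^{-i\psi}2\pi i\zeta(\lambda))$. Hence
$$\re\big(e^{-i\psi}(f^\psi_{p,\mu}-f(x))\big)\le s_p\cos(\psi-\phi)\qquad\text{for }\mu\in(-\infty,\nu_p]+Z_p .$$
For $\psi=\arg(-\delta(\lambda))$, equality holds on the whole line through the forward side parallel to $\delta$. If $p\ne p_0$, Lemma \ref{extremal} gives a weight at $s_\delta p$ on such a line, and (\ref{edge}) then yields $s_p<s_{s_\delta p}$. So the maximum of $s_p$ is attained only at $p_0$. This proves (\ref{growth}), with strict inequality for $p\ne p_0$.

Now take $\psi=\phi'-\pi/2$. At $p_0$, equality holds for a single weight, which represents the label $x$ itself. All other inequalities are strict and so remain valid for small $\e$. This gives the second assertion for any regular $\phi$ in the stated interval.

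{\it Zone II.} Write $\lambda=a\beta_0+O(|\alpha(\lambda)|)$. Let $C$ be the block of $x$, and put $m_C=m_p(\beta_0)$ for $p\in C$. Then $g_{C'}-g_C=a\ell(m_{C'}-m_C)+O(1)$. We choose $\phi$ so that, with a constant $c_0>0$ independent of $\ell$:
\begin{itemize}
\item $|\alpha(\beta_\phi)|\ge c_0|\alpha(\lambda)|$;
\item $\eta_\phi(g_{C'}-g_C)$ is at distance at least $c_0$ from $2\pi\re(e^{-i\phi}a)\Z$ for all pairs of blocks with $m_{C'}\ne m_C$.
\end{itemize}
Each condition fails only on a set of phases of measure $O(c_0)$. For the second, this is because the quotient of the two quantities is an affine function of $\tan(\arg a-\phi)$ with slope of order $\ell$.

Translate $x$ so that it is a critical point of $\Phi_0$ with $|\im w|\le2\pi$, or the label $(p,0)$. By (\ref{compare}) and the first condition, the weights of $e_x$ satisfy $\mu(\lambda)=o(1)$.

Let $E$ be the object of Lemma \ref{window} for the following cuts. On $C$ we keep the cuts just below and above $x$. On a later block $C'$ we cut according to the sign of $\eta(g_{C'}-g_C+2\pi ia\mu(\beta_0))$. We may put the other blocks with $m_{C'}=m_C$ before $C$, so that $E$ vanishes on them. The weights of $E$ on a later block satisfy $\mu(\beta_0)=O(\ell)$. Apply Lemma \ref{extremal} with $\beta'=\beta_0$, for both orientations. By induction on the blocks, all weights of $E$ lie within $O(\ell)$ of the convex hull of the weights of $e_x$. Therefore $\mu(\lambda)=a\mu(\beta_0)+o(1)$ for all of them.

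By (\ref{compare}) and the second condition, $E$ satisfies the conditions which define $E_x^\phi$. So $E=E_x^\phi$. For a weight $\mu$ on a later block, the number
$$g_{C'}-g_C+2\pi i\mu(\lambda)=a\big(\ell(m_{C'}-m_C)+2\pi i\mu(\beta_0)\big)+O(1)$$
has bounded height. It is thus of the form $-re^{i\phi}+O(1)$, with $r$ positive of order $\ell$, and its $\phi'$-height is large. So $\eta^-_{\phi'}(E)$ is computed on $C$, where it equals $\eta^-_{\phi'}(e_x)$. The function $\eta_{\phi'}(\Phi_0)$ is at least $\eta_{\phi'}(x)$ along the arc of $e_x$, and this arc crosses the $\phi'$-descending arc through $x$ once. Hence $\eta^-_{\phi'}(e_x)=\eta_{\phi'}(x)$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{weak}]
Let $\phi<\phi'$ be as in Lemma \ref{rotate}, and let $S$ be the support of $E_x^{\phi'}$ with respect to the collection $E^\phi$. The lower $\phi'$-heights of the objects $E^\phi_{x'}$ are the distinct numbers $\eta_{\phi'}(x')$. Hence $\min_S\eta_{\phi'}=\eta_{\phi'}(x)$.

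Let $x''$ be the element of $S$ with the largest $\phi$-height. Then $\RHom(E^\phi_{x''},E_x^{\phi'})\ne0$. By (\ref{vanish}) we get $\eta_{\phi'}(x'')\le\eta_{\phi'}(x)$, so $x''=x$. Thus all $x'\in S$ satisfy $\eta_{\phi'}(x')\ge\eta_{\phi'}(x)$ and $\eta_\phi(x')\le\eta_\phi(x)$. These inequalities force $\re F(x')\le\re F(x)$. It follows that the maximum of $\re F$ over the support of an object is the same for $\phi$ and $\phi'$. It is therefore the same for all regular phases in $[-1/40,1/40]$.

For each $b$ with $1.2\le|b|\le3$ there is a phase in this interval such that $(b+i\xi,\phi)$ is regular for all $|\xi|\le5$. If no root vanishes on $b$, take $\phi=0$. If $\alpha(b)=0$, take a small $\phi>0$; then $\alpha(\beta_\phi)=0$ only where $\alpha(\lambda)=0$. By compactness, finitely many open sets of $b$, each with an interval of phases, are enough.

Over a generic $y$, choose such a phase generically, and attach $E_x^\phi$ to the ray from each label in $\Omega_0$. This is an exceptional collection. For labels at bounded distance in $\Lambda$ this is (\ref{vanish}). Labels which are farther apart give orthogonal objects, because only finitely many objects occur up to twist. So we obtain a marking. It is locally constant in $(y,\tau)$, since the conditions defining $E_x^\phi$ are.

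When the real parts are distinct, a marking is determined by the flag of subcategories generated by the paths in the half-planes $\re F<c$. We have shown that this flag is independent of $\phi$. The remaining assertions are clear from the construction.
\end{proof}

\section{Extension to small equivariant parameters}

Put $\varphi_0(b)=|b|^2-4$. Choose a smooth function $\varphi_1\ge\max(\varphi_0,1)$ with positive definite Hessian, equal to $\varphi_0$ for $|b|\ge5/2$. For $0\le s\le1$ let
$$\Omega_s=\{(y,v)\mid|b|<3,\ 2\e\re v<(1-s)\varphi_0(b)+s\varphi_1(b)\}\subset\C^3 .$$

\begin{lemma}\label{hartogs}
Every local system on $\Omega_0\setminus\Sigma$, with an arbitrary discrete structure group, extends to $\Omega_1\setminus\Sigma$.
\end{lemma}

\begin{proof}
We first extend across one point of the upper boundary of $\Omega_s$. The complement of $\Omega_s$ is a tube over a strictly convex set, so it is strictly pseudoconvex there. Choose local coordinates $(w_1,w_2,w_3)$ in which it is strictly convex and lies in $\{\re w_3\le0\}$. After adding to $w_3$ a small generic quadratic form in $w_1,w_2$, we may assume that $\Sigma\cap\{w_3=0\}$ is a reduced curve. By Weierstrass preparation there is an arbitrarily small polydisc $D_1\times D_2\times D_3$ in which $\Sigma$ is proper over $D_2\times D_3$, and in which its discriminant is proper over $D_3$.

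Let $D\subset D_3$ be convex and open. By Zariski--van Kampen, applied twice, the fundamental group of $(D_1\times D_2\times D)\setminus\Sigma$ is the free group of a general $w_1$-disc modulo the braid monodromy of one general $w_2$-disc. So it does not depend on $D$. The same holds for slightly tilted slabs, in which $w_3$ is replaced by $w_3+\nu_1w_1+\nu_2w_2$. Tilted and untilted slabs can be nested alternately. Hence all inclusions between slabs induce isomorphisms of these groups.

Take a slab $W$ over a small disc in $\{\re w_3>0\}$. The local system on $W\setminus\Sigma$ extends to the polydisc minus $\Sigma$. Near the origin, $\Omega_s$ is covered by slightly tilted half-slabs which contain $W$ and lie in $\Omega_s$. On each of them, the identity over $W$ extends uniquely to an isomorphism between the extension and the given local system. These isomorphisms agree, because the intersection of two half-slabs is convex and contains $W$. So the local system extends across the point. In the same way, isomorphisms of local systems extend uniquely.

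The local extensions therefore glue. The hypersurface $\Sigma$ is periodic in $\im y$ and bounded in $\im v$, and the boundary moves only over $|b|\le5/2$. So we obtain an extension to $\Omega_{s'}\setminus\Sigma$ for some $s'>s$. Since $\Omega_s=\bigcup_{s''<s}\Omega_{s''}$, Zorn's lemma finishes the proof.
\end{proof}

Below, $K$ denotes constants independent of $\e$. Put $Q_y(\mu)=2\pi^2\e|\mu|^2-2\pi\mu(\im y)$. From $F=\sigma y-\frac\e2\sigma^2-\mathsf E$ we see that, for bounded $y$,
\begin{equation}\label{Q}
\re F=Q_y(\mu)+O(1)\qquad\text{if }\sigma=2\pi i\mu+O(1).
\end{equation}

\begin{proposition}\label{all}
The markings of Proposition \ref{weak} over $|b|>2.6$ extend to a locally constant family of markings of the fibres of $\Sigma$ over $|b|<3$, in the half-plane $2\e\re v<1/2$. It is compatible with $\Lambda$ and with translations of $h$.

Let $\cF_c(y)$ be the subcategory generated by the paths in $\{\re F<c\}$, for $c<1/5\e$ and $|\im y|\le|b|+1/100$. Then the weights of the objects of $\cF_c(y)$ satisfy $Q_y(\mu)\le c+K$. Any fixed object lies in $\cF_K(y)$ for $y$ near $0$, where $K$ may depend on the object.
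\end{proposition}

\begin{proof}
Locally in $y$, a half-plane whose boundary avoids $\Sigma$ gives a region to which Lemma \ref{twists} applies. So the markings of Proposition \ref{weak} define a local system on $\Omega_0\setminus\Sigma$, trivialized near $\re v=-\infty$. Its structure group is the group of permutations of the isomorphism classes of equivariant objects on $K_X$ supported on $X$. Extend it by Lemma \ref{hartogs}.

To reach a general $y$, start from a point with the same imaginary part and with $|b|=2.75$, and move $b$ radially inwards, avoiding the discriminant. We have $dF=\sigma\,dy$, where $dy$ is real and $\re\sigma$ is bounded. So each $\re F$ changes by at most $K$, and each $\re v$ decreases by at most $K$. Start with the half-plane $2\e\re v<1$, and shrink it at this rate. No point of $\Sigma$ enters it, and it stays in $\Omega_1$. We can therefore transport the marking to the half-plane $2\e\re v<1/2$ over $y$.

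The twists of the transported marking give the monodromy of the extended local system. By Lemma \ref{twists} they determine the marking. Hence it is independent of the path and locally constant in $y$. Transport along a fixed path commutes with small changes of $\tau$, with $\Lambda$, and with translations of $h$.

The same transport shows that $\cF_c$ at either end of the path is contained in $\cF_{c+K}$ at the other end. The last two assertions follow from this, from (\ref{Q}), and from Proposition \ref{weak}.
\end{proof}

\section{The exceptional collection on $X$}

We first let $\tau$ range over a compact set on which the $\im u_j$ are distinct. Near $\lambda=0$ the cover $\cS$ is then unramified. We write the labels as pairs $(j,\mu)$, with $\sigma=\sigma_j(\lambda)+2\pi i\mu$, and we call $\re v$ the {\it level} of a label.

Fix a large constant $M$. We consider the region where $|b|\le M\e$ and the level is at most $M$. By (\ref{size}), there $\beta=O(\e)$, $\xi=O(\sqrt\e)$ and $\im v=-\im u_j+O(\sqrt\e)$. So the $N$ sheets occupy disjoint horizontal strips. The function $F$ is defined for real $\mu$ as well, and $\partial F/\partial\mu=2\pi i\lambda$. Hence two labels on one sheet satisfy
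\begin{equation}\label{near}
\begin{split}
\im(v_{j,\mu}-v_{j,\mu'})&=O(\e|\mu-\mu'|),\\
\sigma_{j,\mu}-\sigma_{j,\mu'}&=2\pi i(\mu-\mu')+O(\e|\mu-\mu'|).
\end{split}
\end{equation}

Let $y$ be arbitrary, possibly on the discriminant, and consider the labels of a given level. Near $y$, their horizontal paths give objects $G_x$ in the corresponding graded piece of the filtration $\cF$.

Labels with the same $v$ give mutually orthogonal objects. Indeed, they have different $\sigma$, so a small loop on a general line through $y$ acts on them by the full twist. The full twist acts by the Serre functor of the subcategory which they generate \cite{Bo}. Since the marking is locally constant, this functor preserves each $G_x$ up to shift, and orthogonality follows from Serre duality.

Thus the $G_x$ are well defined near $y$. Draw an arrow $x\to x'$ if $x\ne x'$ and $\RHom(G_x,G_{x'})\ne0$. Arrows strictly increase $\im v$. Call a pair of labels {\it linked} if it is joined by a directed path.

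The graded pieces at nearby points and levels are obtained by keeping some of the $G_x$ and dividing by some of the others. Such a quotient does not change $\RHom(G_x,G_{x'})$, unless a directed path from $x$ to $x'$ passes through the objects divided out. Consequently:
\begin{itemize}
\item being linked is a closed condition;
\item an arrow $x\to x'$ which is the only directed path from $x$ to $x'$ persists near $y$, along the real hypersurface on which $x$ and $x'$ have the same level.
\end{itemize}

\begin{lemma}\label{nolink}
For small $\e$, no two labels of the same sheet are linked in this region.
\end{lemma}

\begin{proof}
For a linked pair $x=(j,\mu)$, $x'=(j,\mu')$, put
$$\mathsf r=\frac{|v(x')-v(x)|}{|\mu'-\mu|},\qquad\mathsf m=\mathsf r+|b|+\e\re v(x).$$
If such a pair exists in the region, then $\mathsf m=O(\e)$ for it, by (\ref{near}). Minimize $\mathsf m$ over the linked pairs of this sheet in a region defined by a much larger constant $M'$. Modulo $\Lambda$ this is a compact set. The level is bounded below, so the minimum is attained in the interior.

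All labels on a directed path from $x$ to $x'$ lie in the same strip, hence on the same sheet. By the triangle inequality, some arrow of a longest such path has a ratio at most $\mathsf r$. So we may assume that $x\to x'$ is an arrow and is the only directed path between its ends. In particular $\mathsf r>0$.

Move $y$ at unit speed so that $v(x')-v(x)$ stays imaginary and decreases in modulus. The pair remains linked. By (\ref{near}), $\mathsf r$ decreases at a rate greater than $6$. The term $|b|$ changes at a rate at most $1$. So does $\e\re v(x)$, because $\e\,dv=-\lambda\,dy$. This contradicts minimality.
\end{proof}

The horizontal paths of the sheet $j$ stay in their strip, and they generate a filtration $\cF^j$. Let $E_{j,\mu}$ generate the left orthogonal of the preceding step of $\cF^j$ in the step of $(j,\mu)$. By Lemma \ref{nolink}, all graded pieces of $\cF^j$ are generated by mutually orthogonal objects. So $E_{j,\mu}$ does not change when two levels cross, and it is locally constant in $(y,\tau)$. By equivariance, $E_{j,\mu}=E_j(\mu)$, where $E_j=E_{j,0}$.

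By Proposition \ref{all}, the weights of $E_j$ satisfy $|\mu|\le K\e^{-1/2}$, with $K$ independent of $M$. So $\RHom(E_k,E_j(\mu))=0$ for $|\mu|>3K\e^{-1/2}$.

Suppose that $0<|\mu|\le3K\e^{-1/2}$, and move $\im y$ along a segment in the direction of $\mu$. The levels of $(j,0)$ and $(j,\mu)$ then occur in both orders. If $M$ is large, both stay below $M$. Hence $\RHom(E_j,E_j(\mu))=0$.

So the objects of one sheet are mutually orthogonal, and they are the objects of the horizontal paths. Number the sheets by decreasing $\im u_j$. The order of the strips gives $\RHom(E_k,E_j(\mu))=0$ for $k>j$ and all $\mu$. Summing over $\mu$, we see that $(E_1,\dots,E_N)$ is an exceptional collection in $D^b(X)$. It is full: finitely many line bundles generate $D^b(X)$, and they lie in $\cF_c(y)$ for a bounded $c$.

\begin{proof}[Proof of Theorem \ref{key}, except for {\rm(b)}]
Where the $\im u_j$ are distinct, attach $E_j$ to the horizontal path from $-u_j$. Consider a general compact path in $\cB^\circ$. We claim that, for small $\e$, the markings at its ends are related by transport. Cut the path into intervals of two kinds. On those of the first kind the $\im u_j$ are distinct, and the $E_j$ are constant.

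On those of the second kind, the $\re u_j$ are distinct and vary by much less than their gaps, and the $\im u_j$ are distinct at the endpoints. Fix a general $y$ very close to $0$, and let $c$ be midway between two consecutive numbers $-\re u_j$. At each endpoint, the image of $\cF_c(y)$ generates the subcategory $\langle E_j\mid-\re u_j<c\rangle$ of $D^b(X)$. This remains true after a small change of $c$. The derivatives of $F$ in $\tau$ are bounded independently of $\e$. So, if the interval is short, $\cF_c$ at either endpoint lies in $\cF_{c'}$ at the other, with $c'$ close to $c$. The two flags in $D^b(X)$ therefore coincide, and they determine the markings. This proves the claim.

The fundamental group of $\cB^\circ/H^2(X,2\pi i\Z)$ is finitely generated. Fix a base point, and choose one $\e$ which serves for the lifts of a set of generators. By the claim and Proposition \ref{all}, transport along each lift tensors the marking with the corresponding line bundle. So transport from the base point defines a locally constant family which satisfies (a).
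\end{proof}

\section{Asymptotics of the flat sections}

When $\tau$ varies, the asymptotic basis changes by the same mutations as a marking \cite[Sections 2 and 4]{GGI}. So it suffices to prove (b) at the base point. We choose it with distinct $\re u_j$ and distinct $\im u_j$.

In orthonormal coordinates, take $y_0$ very close to $(1,i)$, such that the line $\C y_0$ does not lie in the discriminant of $\Sigma$. We work on the disc $y=ay_0$, $|a|\le2.75$. On this disc $|\im y|\approx|b|\approx|a|$. For $E\in\cD$, let $g_E(a)$ be the upper semicontinuous regularization of
$$\limsup_{z\to+0}z\log\|\cZ_E(ay_0,z)\|.$$
By Lemma \ref{crude} it is subharmonic, or identically $-\infty$. Expand $E$ in a fixed basis of $K_T(X)$. By localization, the exponents of the coefficients lie within bounded distance of the convex hull of the weights of $E$. Hence
\begin{equation}\label{gcrude}
g_E(a)\le K+\max_p\max_{\mu\in\wt_p(E)}\big(-2\pi\mu(\im y)\big).
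\end{equation}

\begin{lemma}\label{wkb}
At all but finitely many points of the circle $|a|=2.75$,
$$g_E(a)\le\max_p\max_{\mu\in\wt_p(E)}\re f^0_{p,\mu}(y).$$
\end{lemma}

\begin{proof}
We exclude the points at which a root or a difference $m_{p'}-m_p$ takes a real value. By Stirling's formula and (\ref{fp}), it is enough to prove the following locally uniformly. The solution of
$$zs\partial_s\mathsf w=-(c_1\star-a_p(s))\mathsf w$$
which is holomorphic at $s=0$, and equal there to the class of $p$, is bounded at $s=t$ as $z\to0$. Here $s$ replaces $t$ in the quantum product.

Diagonalize $c_1\star$ for $|s|\le2t$, and normalize the eigenvectors suitably. The equation becomes
$$s\partial_s\mathsf w_{p'}+z^{-1}(a_{p'}-a_p)\mathsf w_{p'}=s(B\mathsf w)_{p'},$$
where $B$ is holomorphic with zero diagonal. For $p'\ne p$, put $\Delta_{p'}=m_{p'}-m_p$, and let $V_{p'}$ be the vector field $\frac{\Delta_{p'}}{a_{p'}-a_p}s\partial_s$.

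The $\Delta_{p'}$ are pairwise non-proportional, since the $m_p$ lie on a sphere. So all of them except at most one make a definite angle with the real axis. Choose a coordinate which linearizes $V_{p'}$ for the remaining one, and a round disc in this coordinate containing $t$. For each $p'$ there is then a number $\theta$ such that $\re(\theta\Delta_{p'})>0$ and $-\theta V_{p'}$ points into the disc.

Integration along this flow inverts $V_{p'}+\Delta_{p'}/z$ on bounded holomorphic functions, with norm $O(z)$. The component $\mathsf w_p$ is obtained from the others by integrating from $0$. So for small $z$ the equation is solved by a contraction, and the solution is bounded. It is unique because no $\Delta_{p'}$ is real.
\end{proof}

\begin{proof}[Proof of Theorem \ref{key}{\rm(b)}]
For general $a$ put $H_E(a)=\inf\{c\mid E\in\cF_c(y)\}$, and
$$\Xi(a)=\max\Big(0,\ \sup_E\big(g_E(a)-H_E(a)\big)\Big),$$
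where $E$ ranges over the nonzero objects with $H_E<1/6\e$. By (\ref{gcrude}) and Proposition \ref{all}, $\Xi$ is bounded. For the same reason, objects with $H_E>1/10\e$ contribute negative terms.

Near a general $a$, a system of parallel rays gives constant objects $E_x$. Then $H_E$ is the maximum of $\re F(x)$ over the support of $E$, and $g_E$ is at most the maximum of the $g_{E_x}$. So $\Xi$ is locally the maximum of $0$ and of finitely many subharmonic functions $g_{E_x}-\re F(x)$. Thus $\Xi$ is subharmonic outside a finite set.

On the boundary circle we use the objects of section 4. By (\ref{gcrude}) and (\ref{Q}), the term $g_{E_x}-\re F(x)$ is negative unless $|\sigma(x)|=O(\e^{-1/2})$. In that case $\lambda(x)=y-\e\sigma$ is close to $y$ and lies in zone I. Let $o(1)$ now refer to $\e\to0$. By (\ref{growth}) with $\psi=0$, every $\mu\in\wt_p(E_x)$ satisfies
$$\re f^0_{p,\mu}(y)\le\re f(x)+\e\re\sigma^2+o(1)=\re F(x)+\frac\e2\re\sigma^2+o(1)\le\re F(x)+o(1).$$
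The last step uses that $\re\sigma$ is bounded. By Lemma \ref{wkb}, $\Xi\le o(1)$ on the circle outside a finite set. By the maximum principle, $\Xi\le o(1)$ on the disc.

Near $a=0$ we have $H_{E_j}\le\re F_{j,0}$, and $F_{j,0}=-u_j+O(\e)$ at $a=0$. The mean value inequality gives
$$g_{E_j}(0)\le-\re u_j+o(1).$$
So, for small $\e$, the section $\cZ_{E_j}$ lies in the span of the asymptotic solutions with $\re u_k\ge\re u_j$. The basis $(\cZ_{E_j})$ and the asymptotic basis thus define the same flag when they are ordered by real parts.

Both bases are semiorthonormal for the Euler form when they are ordered by decreasing $\im u_j$; for the asymptotic basis see \cite[Section 2]{GGI}. Apply to both the mutations which take the horizontal paths to a distinguished system ordered by real parts. We obtain two semiorthonormal bases adapted to the same flag, and these agree up to signs. Undoing the mutations shows that the original bases agree up to signs.
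\end{proof}

\end{document}
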